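# Sudakov minoration for all log-concave measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every log-concave random vector satisfies the Sudakov minoration principle with a universal constant, as conjectured by Latała and by Mendelson, Milman and Paouris. We also prove the generalized dual Sudakov conjecture of the latter authors, and we extend the subgaussian comparison theorem to every log-concave reference measure.

## 1. Introduction

Latała [L14, Section 1] and, independently, Mendelson, Milman and Paouris [MMP] conjectured the following extension of Sudakov's inequality. It is our main result.

**Theorem A.** There is a universal $c>0$ with the following property. Let $X$ be a log-concave random vector in $\mathbb R^n$, and let $p\ge1$ and $A>0$. Suppose that $T\subset\mathbb R^n$ satisfies $|T|\ge e^p$ and $\|\langle t-s,X\rangle\|_p\ge A$ for all distinct $s,t\in T$. Then
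$$\mathbb E\sup_{s,t\in T}\langle t-s,X\rangle\ge cA.$$

The centroid body $Z_p(X)$ is the convex body with support function $t\mapsto\|\langle t,X\rangle\|_p$. The next statement is the generalized dual Sudakov conjecture of [MMP].

**Theorem B.** Let $X$ have a symmetric log-concave density, let $K$ be a symmetric convex body, and let $p\ge1$. Then $Z_p(X)$ can be covered by at most $4e^{12p}$ translates of $128\,\mathbb E\|X\|_K\cdot K$.

The third result says that the Laplace transform of a log-concave vector determines all its expected suprema, monotonically and up to a universal factor.

**Theorem C.** Let $X$ be centered and log-concave. Let $Y$ be any random vector with $\mathbb Ee^{\langle t,Y\rangle}\le\mathbb Ee^{\langle t,X\rangle}$ for all $t$. Then
$$\mathbb E\varphi(Y)\le\mathbb E\varphi(6000X)\quad\text{for every convex }\varphi:\mathbb R^n\to\mathbb R.$$

In particular, suppose that $X$ is symmetric and log-concave, and that $\|\langle t,Y\rangle\|_p\le\|\langle t,X\rangle\|_p$ for all $t$ and all even $p$. Then $\mathbb E\|Y\|\le6000\,\mathbb E\|X\|$ for every norm. To see this, multiply $Y$ by an independent random sign and expand the exponential.

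### Previous results

Theorem A was known in the following cases:

- Gaussian vectors (Sudakov) and log-concave product measures (Talagrand, Latała); see [L14].
- Rotationally invariant measures and uniform measures on $\ell_r$ balls [L14].
- General $X$, provided that $|T|\ge e^{e^p}$, or $p\ge2n\log(n+e)$, or the variables $\langle t,X\rangle$ are uncorrelated [L14].

The strongest recent result is due to Bednorz, Martynek and Meller [BMM], who present a proof for unconditional $X$.

Theorem B was proved in [MMP] for ellipsoids, for $p\ge n$, and for cubes up to logarithmic factors in the dimension.

For Gaussian $X$, Theorem C is Talagrand's subgaussian comparison theorem, in the convex-order form due to van Handel [vH]; see also [ST]. For independent symmetric coordinates, expected suprema were characterized in [BL, LZ] for random signs and in [HWW] for log-concave tails.

For general log-concave vectors, Zhang [Z] recently proved the comparison of weak and strong moments. That theorem bounds higher moments of a norm in terms of its mean and the weak moments. Theorems A–C bound the mean from below.

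### Method

We start from the Bayesian argument of Pathak and Zhivotovskiy [PZ], which builds on work of J. Liu and I. Zadik. One fixes a single prior on the index, observes the index through a noisy channel, and redraws it from the posterior. The resulting information inequalities are then summed over all scales.

The channel in [PZ] is a translation. It requires a quadratic bound on the relative entropy between translates, which fails for every compactly supported measure. Zhang [Z, Section 2] combined displacement interpolation with a resampling step that he credits to Hu, Wang and Wu. This compares a law $\nu$ with a log-concave law $\mu$, with a bounded constant, at information levels above $D(\nu\|\mu)$.

Our main new step, Theorem 1, removes this threshold. We first condition both measures so as to nearly minimize a penalized entropic distance between them. The comparison then holds at all scales. This device is inspired by the proof of Marton's conjecture in [GGMT].

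Theorem B follows at once from Theorem 1. Theorems A and C each need a further extremal argument. We do not use the majorizing measures, slicing or KLS theorems.

## 2. Preliminaries

Throughout, $\mu$ is a centered log-concave probability measure with a density on $\mathbb R^n$. We write $D(\nu)=D(\nu\|\mu)$ for relative entropy, $I$ for mutual information and $H$ for Shannon entropy. Put
$$\Lambda(t)=\log\int e^{\langle t,x\rangle}d\mu(x),\qquad \Lambda^*(y)=\sup_t\,\big(\langle t,y\rangle-\Lambda(t)\big).$$

All laws below have finite first moment; this is automatic when $D(\nu)<\infty$. If $Y\sim\nu$, then $b(\nu)=\mathbb EY$, $\nu^\circ$ is the law of $Y-b(\nu)$, and $c\cdot\nu$ is the law of $cY$. We write $\alpha\preceq\beta$ if $\int\varphi\,d\alpha\le\int\varphi\,d\beta$ for all convex $\varphi$, and we use the same notation for random vectors.

For a finitely supported law $\pi$ and a nonempty finite set $T$, define
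$$W(\pi,\nu)=\max\{\mathbb E\langle\theta,Y\rangle:\theta\sim\pi,\ Y\sim\nu^\circ\},\qquad w(T,\nu)=\int\max_{t\in T}\langle t,y\rangle\,d\nu^\circ(y).$$
Both quantities are nonnegative and invariant under translation of either argument. If $\pi$ is supported on $T$, then $W(\pi,\nu)\le w(T,\nu)$. All extrema over couplings used below are attained, by weak compactness and lower semicontinuity of relative entropy.

We use five standard facts.

**(F1) Chain rule.** Let $Y\sim\nu$, let $U$ take finitely many values, and let $\nu_u$ be the law of $Y$ given $U=u$. Then $\mathbb ED(\nu_U)=D(\nu)+I(U;Y)$.

**(F2) Displacement convexity.** Let $D(\nu_i)<\infty$ for $i\le k$, and let $(a_i)$ be convex weights. There is a coupling $Y_i\sim\nu_i$ such that
$$D\Big(\operatorname{law}\sum a_iY_i\Big)\le\sum a_iD(\nu_i).$$
For two laws with finite second moments, this is McCann's displacement convexity; see [AGS, Section 9.4]. Conditioning on large balls and taking a weak limit removes the moment assumption. General $k$ follows by induction and gluing.

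**(F3) Tilts.** We have $\Lambda^*(b(\nu))\le D(\nu)$. If $\Lambda^*(y)<\infty$, then some $\nu$ has $b(\nu)=y$ and $D(\nu)=\Lambda^*(y)$.

The inequality is the Gibbs variational principle, and it holds for any reference measure. For the second claim, $y$ must be interior to the support of $\mu$, since $\mu$ has a density. Hence the supremum defining $\Lambda^*(y)$ is attained at some $t$. The domain of $\Lambda$ is open, because integrable log-concave functions decay exponentially. So $\nabla\Lambda(t)=y$, and $d\nu=e^{\langle t,x\rangle-\Lambda(t)}d\mu$ works.

**(F4) Convex order.** By Strassen's theorem [S], $\alpha\preceq\beta$ if and only if there are $Y\sim\alpha$ and $X\sim\beta$ with $\mathbb E[X\mid Y]=Y$. Moreover,
$$\alpha^\circ\preceq\beta^\circ\iff W(\pi,\alpha)\le W(\pi,\beta)\ \text{ for all finitely supported }\pi.$$
The forward implication follows from Strassen's theorem. For the converse it suffices to test maxima of finitely many affine functions. For such a function, take $\pi$ to be the law of the maximizing slope under $\alpha^\circ$.

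**(F5) Duality.** Let $L$ be a random variable with full support on a finite set $R$. Give the space of maps $R\to\mathbb R^n$ the inner product $\mathbb E\langle f(L),y(L)\rangle$. By (F4), the set
$$\mathcal K(L,\nu)=\{y:\ y(L)\preceq\nu^\circ\}$$
is compact and convex, and its support function at $f$ is $W(\operatorname{law}f(L),\nu)$.

By Kantorovich duality, for each $f$ there is $g:R\to\mathbb R$ such that
$$\int\max_{i\in R}\big(\langle f(i),x\rangle-g(i)\big)\,d\nu^\circ(x)=0,\qquad \mathbb Eg(L)=W(\operatorname{law}f(L),\nu).$$
The first identity implies that $g\ge0$, and that $w(f(R'),\nu)\le\max_{R'}g$ for every nonempty $R'\subset R$.

## 3. Shrinking a measure at small entropy cost

**Theorem 1.** Let $D(\nu),D(\rho)<\infty$. There is a law $\nu_*$ such that
$$\nu_*\preceq\nu,\qquad \nu_*^\circ\preceq4\cdot\rho^\circ,\qquad D(\nu_*)\le6\big(D(\nu)+D(\rho)\big).$$
In particular, $b(\nu_*)=b(\nu)$.

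**Proof.** *Step 1: a nearly minimal splitting.* Let $M(\alpha,\beta)$ be the minimum of $D(\operatorname{law}\frac{X+Y}2)$ over couplings $Y\sim\alpha$, $X\sim\beta$. By (F2),
$$0\le M(\alpha,\beta)\le\tfrac12\big(D(\alpha)+D(\beta)\big).$$

A *splitting* consists of a finitely valued random variable $U$ and laws $\nu_u,\rho_u$ whose mixtures over $U$ are $\nu$ and $\rho$. Define its cost by
$$F=\mathbb E\Big[\tfrac35\big(D(\nu_U)+D(\rho_U)\big)-M(\nu_U,\rho_U)\Big].$$
Then $F\ge\frac1{10}\mathbb E[D(\nu_U)+D(\rho_U)]$. The trivial splitting has cost at most $\frac35(D(\nu)+D(\rho))$.

Fix $\varepsilon>0$ and a splitting whose cost is within $\varepsilon$ of the infimum. It satisfies
$$\mathbb ED(\nu_U)\le6\big(D(\nu)+D(\rho)\big)+10\varepsilon.\tag{1}$$

*Step 2: an information inequality.* Let $\theta$ be finitely valued and independent of $U$. Take any joint laws of $(U,\theta,Y)$ and $(U,\theta,X)$ under which $Y\sim\nu_u$ and $X\sim\rho_u$ given $U=u$. Let $\nu_{U,\theta}$ and $\rho_{U,\theta}$ be the conditional laws given $(U,\theta)$.

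Given $(U,\theta)$, couple $X$ and $Y$ so as to attain $M(\nu_{U,\theta},\rho_{U,\theta})$, and put $Z=(X+Y)/2$. By (F1),
$$\mathbb EM(\nu_{U,\theta},\rho_{U,\theta})=\mathbb ED(\operatorname{law}(Z\mid U))+I(\theta;Z\mid U)\ge\mathbb EM(\nu_U,\rho_U)+I(\theta;Z\mid U).$$
The splitting indexed by $(U,\theta)$ has cost at least $F-\varepsilon$. Applying (F1) to its other two terms gives
$$I(\theta;Z\mid U)\le\tfrac35\big(I(\theta;X\mid U)+I(\theta;Y\mid U)\big)+\varepsilon.\tag{2}$$

*Step 3: posterior resampling.* Fix a centered, finitely supported prior $\pi$. Let $v_Y(q)$ be the maximum of $\mathbb E\langle\theta,Y\rangle$ over joint laws as in Step 2 with $\theta\sim\pi$ and $I(\theta;Y\mid U)\le q$. Define $v_X(q)$ in the same way. Then
$$0\le v_X(q)\le W(\pi,\rho)\ \text{ for all }q,\qquad v_Y(q)=\mathbb EW(\pi,\nu_U)\ \text{ for }q\ge H(\pi).$$

Put $\kappa=3/4$, and note that $\frac35(1+\kappa^5)+\frac1{200}\le\kappa$. Let $q\ge200\varepsilon$. Take optimizers for $v_Y(q)$ and $v_X(\kappa^5q)$, and form $Z$ as in Step 2. By (2), $I(\theta;Z\mid U)\le\kappa q$.

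Draw $\theta'$ from the conditional law of $\theta$ given $(U,Z)$, using fresh randomness. Then $(U,\theta',Z)$ has the same law as $(U,\theta,Z)$. In particular, $\theta'\sim\pi$ is independent of $U$. By data processing, both $I(\theta';X\mid U)$ and $I(\theta';Y\mid U)$ are at most $\kappa q$. Hence
$$v_Y(q)+v_X(\kappa^5q)=2\,\mathbb E\langle\theta,Z\rangle=2\,\mathbb E\langle\theta',Z\rangle\le v_Y(\kappa q)+v_X(\kappa q).$$

With $q_k=200\varepsilon\kappa^{-k}$ for $k\in\mathbb Z$, this reads
$$v_Y(q_k)-v_Y(q_{k-1})\le v_X(q_{k-1})-v_X(q_{k-5})\qquad(k\ge1).$$
Both sides telescope. Summing up to a large $k$ gives
$$\mathbb EW(\pi,\nu_U)\le4W(\pi,\rho)+v_Y(200\varepsilon).\tag{3}$$

For fixed $\pi$, the last term tends to $0$ with $\varepsilon$, uniformly over splittings. Indeed, any competitor has $I(\theta;Y)\le I(\theta;Y\mid U)\le200\varepsilon$. By Pinsker's inequality, the law of $(\theta,Y)$ is within $10\sqrt\varepsilon$ of $\pi\otimes\nu$ in total variation. The claim follows because $\theta$ is bounded and centered, and $Y$ has the fixed integrable law $\nu$.

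*Step 4: recombination.* Let $a_u=\mathbb P(U=u)$. Couple $Y_u\sim\nu_u$ as in (F2), and let $\nu^\varepsilon$ be the law of $\sum a_uY_u$. Jensen's inequality gives $\nu^\varepsilon\preceq\nu$. Also,
$$D(\nu^\varepsilon)\le\mathbb ED(\nu_U),\qquad W(\pi,\nu^\varepsilon)\le\mathbb EW(\pi,\nu_U)\ \text{ for every }\pi.$$

Since $\nu^\varepsilon\preceq\nu$, these laws are uniformly integrable. Along some sequence $\varepsilon\to0$, they converge in the $1$-Wasserstein metric to a law $\nu_*\preceq\nu$. Lower semicontinuity and (1) give the entropy bound. By (3), $W(\pi,\nu_*)\le4W(\pi,\rho)$ for all $\pi$. By (F4), $\nu_*^\circ\preceq4\cdot\rho^\circ$. ∎

Combining Theorem 1 with (F3) gives our substitute for translation.

**Corollary 2.** If $\Lambda^*(y)$ and $D(\rho)$ are finite, there is a law $\nu_y$ with
$$b(\nu_y)=y,\qquad\nu_y^\circ\preceq4\cdot\rho^\circ,\qquad D(\nu_y)\le6\big(\Lambda^*(y)+D(\rho)\big).$$

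## 4. Proof of Theorem B

In this section and the next, $\mu$ is symmetric. For $p>0$ put
$$B_p=\{y:\Lambda^*(y)\le p\},\qquad |t|_{\mu,p}=\max_{y\in B_p}\langle t,y\rangle.$$
The set $B_p$ is a symmetric convex body. Since $\Lambda^*$ is convex and $\Lambda^*(0)=0$,
$$|t|_{\mu,\lambda p}\ge\lambda|t|_{\mu,p}\qquad(0<\lambda\le1).\tag{4}$$

**Lemma 3.** Let $X\sim\mu$ and $\xi=\langle t,X\rangle$. Then $|t|_{\mu,1}\le3\,\mathbb E|\xi|$, and $\|\xi\|_p\le8|t|_{\mu,p}$ for $p\ge1$.

**Proof.** We may assume that $t\ne0$. For a symmetric log-concave variable, $\|\xi\|_p/\Gamma(p+1)^{1/p}$ is nonincreasing in $p$ (Barlow, Marshall and Proschan; see [L14, Section 2]).

With $m=\mathbb E|\xi|$, this gives $\mathbb E\xi^{2k}\le(2k)!\,m^{2k}$, and so $\Lambda(t/(2m))\le\log\frac43$. Therefore $\langle t,y\rangle\le2m(1+\log\frac43)\le3m$ for $y\in B_1$.

It also gives $\|\xi\|_{2p}\le2\|\xi\|_p$. By the Paley–Zygmund inequality and symmetry,
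$$\mathbb P\big(\xi\ge\tfrac12\|\xi\|_p\big)\ge4^{-p}/8\ge e^{-4p}.$$
By (F3), the barycenter of $\mu$ conditioned on this event lies in $B_{4p}$. Thus $|t|_{\mu,4p}\ge\frac12\|\xi\|_p$, and (4) finishes the proof. ∎

**Proposition 4.** Let $N$ be a seminorm with $\int N\,d\mu\le m$, where $m>0$. Then $B_p$ is covered by at most $4e^{12p}$ sets of the form $\{x:N(x-y)\le16m\}$.

**Proof.** For $y\in B_p$, apply Corollary 2 with $\rho=\mu$. We get $D(\nu_y)\le6p$ and $\int N(x-y)\,d\nu_y(x)\le4m$. So the set $E_y=\{x:N(x-y)\le8m\}$ has $\nu_y(E_y)\ge\frac12$. Data processing gives
$$\nu_y(E_y)\log\frac1{\mu(E_y)}\le D(\nu_y)+\log2,$$
and hence $\mu(E_y)\ge\frac14e^{-12p}$.

Points of $B_p$ at mutual $N$-distance greater than $16m$ have disjoint sets $E_y$. A maximal family of such points therefore provides the cover. ∎

Lemma 3 gives $Z_p(X)\subset8B_p$, so Theorem B follows. ∎

## 5. Proof of Theorem A

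We first show that the width of a set can be reduced by any fixed factor. To achieve this we pass to a large subset, move its points a bounded distance, and change the measure slightly.

**Proposition 5.** Let $p\ge1$ and $0<\delta<1$, and let $T$ be finite with $w(T,\mu)\le1$. There are a subset $T'\subset T$, a map $f:T'\to\mathbb R^n$ and a law $\nu$ such that
$$\log\frac{|T|}{|T'|}\le C(\delta)p,\qquad\max_{t\in T'}|t-f(t)|_{\mu,p}\le300,$$
$$D(\nu)\le\delta p,\qquad w(f(T'),\nu)\le300\delta.$$
The constant $C(\delta)$ depends only on $\delta$.

**Proof.** *Step 1: quantization.* Put $q=14p$ and $N(x)=\max_{s,t\in T}\langle s-t,x\rangle$. By symmetry, $\int N\,d\mu\le2$. Proposition 4 gives a map $Q$ on $\delta B_p$ that takes at most $e^q$ values and satisfies $N(y-Q(y))\le32\delta$.

Suppose that $\theta\in T$ and $Y\in\delta B_p$ are random, and that $Q(Y)$ is a function of a random variable $V$. Then
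$$\mathbb E\langle\theta-\mathbb E[\theta\mid V],Y\rangle=\mathbb E\langle\theta-\mathbb E[\theta\mid V],Y-Q(Y)\rangle\le32\delta.\tag{5}$$

*Step 2: a nearly minimal pair.* For nonempty $S\subset T$, let $\pi_S$ be the uniform law on $S$, and set
$$\Phi(S,\nu)=W(\pi_S,\nu)+\frac{D(\nu)}{\delta p}+\frac\delta q\log\frac{|T|}{|S|}.$$
All three terms are nonnegative, and $\Phi(T,\mu)\le1$. Fix $(S,\nu)$ with $\Phi(S,\nu)\le\min\{1,\inf\Phi+\delta\}$. Then
$$D(\nu)\le\delta p,\qquad\log(|T|/|S|)\le q/\delta.\tag{6}$$

Let $\theta\sim\pi_S$, let $V$ be a function of $\theta$, and let $X\sim\nu^\circ$ be coupled with $V$ in any way. We claim that
$$\mathbb E\langle\mathbb E[\theta\mid V],X\rangle\le\frac{I(V;X)}{\delta p}+\frac\delta qH(V)+\delta.\tag{7}$$

Let $S_v$ be the level sets of $V$, and let $\nu_v$ be the law of $X+b(\nu)$ given $V=v$. Mixing optimal couplings of $\pi_{S_v}$ and $\nu_v$ produces a coupling of $\pi_S$ and $\nu$. Therefore
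$$W(\pi_S,\nu)\ge\mathbb EW(\pi_{S_V},\nu_V)+\mathbb E\langle\mathbb E[\theta\mid V],X\rangle.$$
We also have $\mathbb ED(\nu_V)=D(\nu)+I(V;X)$ and $\mathbb E\log(|S|/|S_V|)=H(V)$. Substituting these three relations into $\mathbb E\Phi(S_V,\nu_V)\ge\Phi(S,\nu)-\delta$ proves (7).

*Step 3: a sequence of tests.* For nonempty $R\subset S$ and $\theta_R\sim\pi_R$, define
$$\Delta(R)=\max\big\{\mathbb E\langle\theta_R,y(\theta_R)\rangle:\ y:R\to\delta B_p,\ \ y(\theta_R)\preceq\nu^\circ\big\}.$$
Taking $y=0$ shows that $\Delta(R)\ge0$. We will find a large $R$ for which $\Delta(R)$ is small.

Let $J=\lceil14/\delta^2\rceil$. We construct successively finer partitions of $S$, starting from the trivial one. Write $R_j$ for the cell of the $j$-th partition that contains $\theta$.

Given partition $j-1$, let $y_j:S\to\delta B_p$ agree on each cell $R$ with an optimizer for $\Delta(R)$. Obtain partition $j$ by splitting each cell according to the value of $Q\circ y_j$. It has at most $e^{qj}$ cells.

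Put $Y_j=\mathbb E[y_j(\theta)\mid R_j]\in\delta B_p$. By (5),
$$\mathbb E\langle\theta,Y_j\rangle=\mathbb E\langle\mathbb E[\theta\mid R_j],y_j(\theta)\rangle\ge\mathbb E\Delta(R_{j-1})-32\delta.$$

The average $\bar Y=J^{-1}\sum_{j=1}^JY_j$ also lies in $\delta B_p$. Put $V=Q(\bar Y)$. This is a function of $\theta$ with $H(V)\le q$. A second application of (5) gives
$$\frac1J\sum_{j=1}^J\mathbb E\Delta(R_{j-1})\le64\delta+\frac1J\sum_{j=1}^J\mathbb E\langle\mathbb E[\theta\mid V],Y_j\rangle.\tag{8}$$

*Step 4: the tests share one information budget.* Conditionally on $R_{j-1}$, we have $Y_j\preceq y_j(\theta)\preceq\nu^\circ$. By Strassen's theorem, we can draw $X_j$ from a kernel depending only on $R_j$ so that
$$\mathbb E[X_j\mid\theta]=Y_j,\qquad\operatorname{law}(X_j\mid R_{j-1})=\nu^\circ.$$
In particular, $X_j$ is independent of $R_{j-1}$. By data processing,
$$I(V;X_j)\le I(V,R_{j-1};X_j)=I(V;X_j\mid R_{j-1})\le I(V;R_j\mid R_{j-1}).$$
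The chain rule now gives $\sum_jI(V;X_j)\le H(V)\le q$.

Replacing $Y_j$ by $X_j$ does not change the expectations in (8). Applying (7) to each $X_j$, we obtain
$$\frac1J\sum_{j=1}^J\mathbb E\Delta(R_{j-1})\le64\delta+\frac q{J\delta p}+2\delta\le67\delta.$$
By Markov's inequality, in one of the partitions the cells with $\Delta\le134\delta$ cover at least half of $S$. Hence some cell $R$ satisfies
$$\Delta(R)\le134\delta,\qquad|R|\ge\tfrac12e^{-qJ}|S|.\tag{9}$$

*Step 5: duality.* The number $\Delta(R)$ is the support function of $\mathcal K(\theta_R,\nu)\cap(\delta B_p)^R$, evaluated at the identity map. The first set contains $0$, and the second contains $0$ in its interior. So the support function of the intersection is the infimal convolution of the two support functions, and the infimum is attained [R, Corollary 16.4.1]. Thus there is $f:R\to\mathbb R^n$ with
$$W(\operatorname{law}f(\theta_R),\nu)+\delta\,\mathbb E|\theta_R-f(\theta_R)|_{\mu,p}=\Delta(R).$$

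Take $g\ge0$ from (F5), and put
$$T'=\{t\in R:\ g(t)+\delta|t-f(t)|_{\mu,p}\le300\delta\}.$$
By Markov's inequality, $|T'|\ge|R|/2$. On $T'$ we have $|t-f(t)|_{\mu,p}\le300$, and (F5) gives $w(f(T'),\nu)\le300\delta$. Finally, (6) and (9) give
$$\log(|T|/|T'|)\le q/\delta+qJ+\log4\le C(\delta)p.\qquad∎$$

We now turn this reduction into a recursion. Fix $r=1200$. Call a set *$a$-separated* if its distinct points are at distance at least $a$.

Let $\mathcal E(p)$ be the supremum of $\log|T|$ over all symmetric log-concave $\mu$ with a density, and all finite $T$ that satisfy $w(T,\mu)\le1$ and are $r$-separated in $|\cdot|_{\mu,p}$. Rescaling $T$ and using (4) shows that, for $0<\lambda\le1$,
$$T\text{ is }a\text{-separated in }|\cdot|_{\mu,p}\ \text{ and }\ w(T,\mu)\le\frac{\lambda a}r\quad\Longrightarrow\quad\log|T|\le\mathcal E(\lambda p).\tag{10}$$

**Proposition 6.** There is a universal $C_0\ge1$ such that $\mathcal E(p)\le C_0p$ for all $p>0$.

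**Proof.** If $w(T,\mu)\le1$, then $\int|\langle s-t,x\rangle|\,d\mu\le2$ for $s,t\in T$. Lemma 3 gives $|s-t|_{\mu,1}\le6<r$. Hence $\mathcal E(p)=0$ for $p\le1$.

Now let $p>1$, and let $(\mu,T)$ be admissible for $\mathcal E(p)$. Define the universal constant $\delta$ by $6072\,\delta=1/(40r)$. Distances refer to $|\cdot|_{\mu,p}$ unless stated otherwise.

*Localization.* By (10), a maximal $4r$-separated subset of $T$ has at most $e^{\mathcal E(p/4)}$ points. So some $T_1\subset T$ of diameter at most $8r$ satisfies $\log|T|\le\mathcal E(p/4)+\log|T_1|$.

Apply Proposition 5 to $T_1$, and put $T_2=f(T')$. Each point moves by at most $300=r/4$. Thus $f$ is injective, and $T_2$ is $r/2$-separated with diameter at most $9r$. Moreover,
$$\log|T|\le\mathcal E(p/4)+C(\delta)p+\log|T_2|.\tag{11}$$

*Symmetrization.* Put $N(x)=\max_{s,t\in T_2}\langle s-t,x\rangle$. Then $N\le9r$ on $B_p$.

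Let $\nu$ be the law from Proposition 5. Its reflection has the same relative entropy, since $\mu$ is symmetric. Theorem 1, applied to $\nu$ and its reflection, gives a law $\rho$ with
$$D(\rho)\le12\delta p,\qquad\rho^\circ\preceq\nu^\circ,\qquad\rho^\circ\preceq(-4)\cdot\nu^\circ.$$
Consequently,
$$\int N\,d\rho^\circ=w(T_2,\rho)+w(-T_2,\rho)\le5\,w(T_2,\nu)\le1500\delta.$$
For each $y\in B_p$, Corollary 2 now gives a law $\nu_y$ with barycenter $y$ and
$$D(\nu_y)+p\int N\,d\nu_y\le6\Lambda^*(y)+pN(y)+6072\,\delta p.\tag{12}$$

*A new log-concave measure.* Define $d\mu'=z^{-1}e^{-pN}d\mu$, where $z\le1$ is the normalizing constant. This measure is symmetric and log-concave. For every law $\sigma$ with $D(\sigma)<\infty$,
$$D(\sigma\|\mu')=D(\sigma)+p\int N\,d\sigma+\log z.\tag{13}$$

Taking $\sigma=\mu'$ in (13), and then $\sigma=\nu_0$, gives
$$p\int N\,d\mu'\le-\log z\le6072\,\delta p.$$
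By symmetry, $w(T_2,\mu')=\frac12\int N\,d\mu'\le1/(80r)$.

Next take $\sigma=\nu_y$ with $y\in B_p$. By (12), (13) and (F3) for $\mu'$,
$$\Lambda^*_{\mu'}(y)\le D(\nu_y\|\mu')\le(6+9r+1)p\le10rp.$$
It follows that $|t|_{\mu',10rp}\ge|t|_{\mu,p}$ for all $t$. So $T_2$ is $r/2$-separated in $|\cdot|_{\mu',10rp}$.

Apply (10) to $\mu'$ at level $10rp$, with $a=r/2$ and $\lambda=1/(40r)$. This gives $\log|T_2|\le\mathcal E(p/4)$. By (11),
$$\mathcal E(p)\le2\mathcal E(p/4)+C(\delta)p\qquad(p>1).$$
Induction over the ranges $p\le4^k$ yields $\mathcal E(p)\le2C(\delta)p$. ∎

**Proof of Theorem A.** We may assume that $T$ is finite. First let $X$ be symmetric. After projecting $T$ onto the linear span of the support of $X$, we may assume that the law $\mu$ of $X$ has a density. The projection is injective on $T$ because of the separation hypothesis.

By Lemma 3, $T$ is $A/8$-separated in $|\cdot|_{\mu,p}$. Put $\lambda=1/(2C_0)$. If $w(T,\mu)\le\lambda A/(8r)$, then (10) and Proposition 6 give $\log|T|\le p/2$, a contradiction. Therefore
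$$\mathbb E\max_{s,t\in T}\langle t-s,X\rangle=2w(T,\mu)\ge c_0A,\qquad c_0=\frac1{8rC_0}.$$

Now let $X$ be general. If $|\langle t-s,\mathbb EX\rangle|\ge A/2$ for some $s,t\in T$, Jensen's inequality finishes the proof. Otherwise let $X'$ be an independent copy of $X$. The vector $X-X'$ is symmetric and log-concave, and for distinct $s,t\in T$,
$$\|\langle t-s,X-X'\rangle\|_p\ge\|\langle t-s,X-\mathbb EX\rangle\|_p\ge A/2.$$
The symmetric case gives
$$2\,\mathbb E\max_{s,t}\langle t-s,X\rangle\ge\mathbb E\max_{s,t}\langle t-s,X-X'\rangle\ge c_0A/2.$$
This last reduction is [L14, Lemma 2.1]. ∎

## 6. Proof of Theorem C

The hypothesis implies that $Y$ is integrable and centered, and that it lies in the linear span of the support of $X$. So we may assume that the law $\mu$ of $X$ has a density.

Conditional expectations of $Y$ also satisfy the hypothesis, and the convex order is preserved under $L_1$ limits. So we may assume that $Y$ takes finitely many values and is not identically zero.

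*An extremal prior.* The set $\mathcal K(Y,\mu)$ lies in the space of maps $f$ with $\mathbb Ef(Y)=0$. Its support function is positive at every nonzero $f$ in that space. Otherwise (F5) would give $g=0$ and $\mathbb E\max_i\langle f(i),X\rangle=0$, which forces $f$ to be constant. Hence $\mathcal K(Y,\mu)$ contains a neighborhood of $0$ in that space.

There is therefore a least $a>0$ such that $M:=Y/a\preceq X$. We must show that $a\le6000$, so suppose that $a>6000$.

The map $y\mapsto y/a$ lies on the relative boundary of $\mathcal K(Y,\mu)$. A supporting functional $f$ at this point gives a centered prior $\pi=\operatorname{law}f(Y)$ with
$$\mathbb E\langle f(Y),M\rangle=W(\pi,\mu)=:W>0.$$

*Choice of scale.* Define
$$v(q)=\max\{\mathbb E\langle\theta,M\rangle:\theta\sim\pi,\ I(\theta;M)\le q\},\qquad G(q)=W-v(q).$$
Since $M\preceq X$, we have $G\ge0$. The function $v$ is concave, so $G$ is continuous on $(0,\infty)$. Also, $G(q)=0$ for $q\ge H(M)$, and $G(q)\to W$ as $q\to0$ by Pinsker's inequality.

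Choose $s>0$ maximizing $qG(q)$. Then
$$G(s)>0,\qquad G(2s)\le\tfrac12G(s),\qquad G(s/7)\le7G(s).\tag{14}$$

*The channel.* Let $(\theta,M_1)$ attain $v(s/7)$ and let $(\theta,M_2)$ attain $v(2s)$, with the same $\theta$. Put $m_i(\theta)=\mathbb E[M_i\mid\theta]$.

Each $aM_i$ has the law of $Y$, whose log-Laplace transform is at most $\Lambda$. The Gibbs variational principle, applied conditionally on $\theta$, gives
$$\mathbb E\Lambda^*(a\,m_1(\theta))\le s/7,\qquad\mathbb E\Lambda^*(a\,m_2(\theta))\le2s.$$
Since $\Lambda^*$ is convex and $\Lambda^*(0)=0$,
$$\mathbb E\Lambda^*\big(4m_1(\theta)+60m_2(\theta)\big)\le121s/a.$$

By Strassen's theorem, draw $X\sim\mu$ from a kernel that depends only on $M_1$ and has mean $M_1$. Let $\rho_\theta$ be the law of $X$ given $\theta$. Then $b(\rho_\theta)=m_1(\theta)$ and $\mathbb ED(\rho_\theta)=I(\theta;X)\le s/7$.

Given $\theta$, apply Corollary 2 to the law $\rho_\theta$ and the point $4m_1(\theta)+60m_2(\theta)$. Draw $Z$ from the resulting law, using fresh randomness. By (F1),
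$$I(\theta;Z)\le6\Big(\frac{121s}a+\frac s7\Big)\le s.$$
Write $Z=60m_2(\theta)+4\bar X$. Given $\theta$, the law of $\bar X$ is dominated by $\rho_\theta$ in convex order. Hence $\bar X\preceq X$.

*Resampling.* Draw $\theta'$ from the posterior of $\theta$ given $Z$. Then $M_2\to\theta\to Z\to\theta'$ is a Markov chain. It follows that $I(\theta';M_2)\le s$ and
$$\mathbb E\langle\theta',m_2(\theta)\rangle=\mathbb E\langle\theta',M_2\rangle\le v(s).$$
Also, $\mathbb E\langle\theta',\bar X\rangle\le W$ by (F4). Therefore
$$60v(2s)+4v(s/7)=\mathbb E\langle\theta,Z\rangle=\mathbb E\langle\theta',Z\rangle\le60v(s)+4W.$$
Equivalently, $60\big(G(s)-G(2s)\big)\le4G(s/7)$. By (14) this gives $30G(s)\le28G(s)$, a contradiction.

Thus $a\le6000$. Since $X$ is centered, $Y\preceq aX\preceq6000X$. ∎

## References

- **[AGS]** L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.
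- **[BL]** W. Bednorz, R. Latała, On the boundedness of Bernoulli processes, *Ann. of Math.* 180 (2014), 1167–1203.
- **[BMM]** W. Bednorz, R. Martynek, R. Meller, Sudakov minoration for unconditional log-concave vectors, arXiv:2609.31782.
- **[GGMT]** W. T. Gowers, B. Green, F. Manners, T. Tao, On a conjecture of Marton, *Ann. of Math.* 201 (2025).
- **[HWW]** X. Hu, H. Wang, X. Wu, Majorizing measures for canonical processes with log-concave tails, arXiv:2609.13959.
- **[L14]** R. Latała, Sudakov-type minoration for log-concave vectors, *Studia Math.* 223 (2014); arXiv:1311.6428.
- **[LZ]** J. Liu, I. Zadik, A Bayesian proof of the Bernoulli theorem, arXiv:2608.11031.
- **[MMP]** S. Mendelson, E. Milman, G. Paouris, Generalized dual Sudakov minoration via dimension reduction – a program, arXiv:1610.09287.
- **[PZ]** R. Pathak, N. Zhivotovskiy, A remark on the majorizing measures theorem for general processes, arXiv preprint, June 2026.
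- **[R]** R. T. Rockafellar, *Convex Analysis*, Princeton University Press, 1970.
- **[S]** V. Strassen, The existence of probability measures with given marginals, *Ann. Math. Statist.* 36 (1965), 423–439.
- **[ST]** A. Song, M. Talagrand, A very short proof of the subgaussian convex-order comparison theorem, arXiv:2610.07876.
- **[vH]** R. van Handel, On the subgaussian comparison theorem, preprint, 2025.
- **[Z]** H. Zhang, Weak and strong moments of log-concave measures, arXiv:2611.18867.
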